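\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{MT}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}

\begin{document}
\title{On complete vacuum spacetimes with arbitrarily large luminosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximum luminosity conjecture states that a gravitating system without past horizons cannot radiate with a power larger than $c^5/G$. We show that it fails for the Einstein vacuum equations, whatever constant is put in front of $c^5/G$. For each $\epsilon>0$ we construct a smooth asymptotically flat vacuum spacetime, causally geodesically complete to the future and to the past, which radiates the fraction $1-\epsilon$ of its mass $M$ within a retarded time $\epsilon M$. This energy enters from past null infinity slowly, at most $\epsilon M$ in an advanced time $M/\epsilon$. The spacetimes describe the collision of two plane short pulses of finite transverse size, each of which compresses the other.
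\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study asymptotically flat solutions $(\cM,g)$ of the Einstein vacuum equations
\begin{equation}\label{eve}
\mathrm{Ric}(g)=0
\end{equation}
in $3+1$ dimensions, in units with $G=c=1$. Let $w$ be a Bondi time on future null infinity $\mathcal I^+$, let $m(w)$ be the Bondi mass and let $N$ be the news tensor. The \emph{luminosity} of the spacetime is given by the mass loss formula \cite{BBM}
\begin{equation}\label{loss}
-\frac{dm}{dw}=\frac1{32\pi}\int_{S^2}|N|^2 .
\end{equation}
It is invariant under scaling, and its unit is $c^5/G$. The purpose of this paper is to show that it obeys no universal bound, even in spacetimes with no horizons and no singularities.

\subsection{Historical results}
Thorne \cite{Th} conjectured that $c^5/G$ bounds the luminosity of every process; see also Gibbons \cite{Gi}. This is often called the Dyson bound, and its history is recounted in \cite{JV}. The usual argument traces a shell of radiation, of energy $M$ and thickness much smaller than $M$, backwards in time. The shell then focuses inside its Schwarzschild radius, so it must have come out of a white hole.

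Cardoso, Ikeda, Moore and Yoo \cite{CIMY} found numerically that outgoing scalar shells can exceed the bound, but in their simulations only when there is a past horizon. They stated the \emph{maximum luminosity conjecture}: the bound holds in every spacetime that is free of past horizons and satisfies the maximum tension principle. The latter condition limits stresses in matter, and there is no matter in this paper. The largest values reported for regular evolutions are about $0.2$ \cite{CIMY,RA}. Larger values occur in the models of \cite{CIMY,JV}, where a metric is prescribed and the matter is read off from its Einstein tensor. These models have no equations of motion for the matter, and for this reason the authors of \cite{CIMY} do not regard theirs as a convincing counterexample.

A counterexample in vacuum requires a large solution of \eqref{eve} that is global in both time directions. Christodoulou's short pulses \cite{Ch} are large, but they form trapped surfaces when they focus. Large complete solutions of the Einstein--scalar field system were constructed by Luk, Oh and Yang \cite{LOY} in spherical symmetry, and by Luk and Oh \cite{LO} near it. Collisions of vacuum pulses were solved locally by Luk and Rodnianski \cite{LR}. Recently Li \cite{Li} showed that two plane short pulses of finite transverse size form an outer trapped surface when their energy is large compared with that size. We treat the opposite regime and solve the collision globally.

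\subsection{The short pulse data and main results}
Write points of $\R^3$ as $(y,z)$, with polar coordinates $(\rho,\vartheta)$ for $y\in\R^2$, and put $\mathsf e=\rho^2d\vartheta^2-d\rho^2$. A \emph{seed} is a pair of smooth functions $\Phi(s,\rho)$ and $\varphi(\rho)$. The function $\Phi$ is even in $s$ and compactly supported in $\{|s|<1,\ \frac12<\rho<R\}$ for some $R$. The function $\varphi$ is constant near $0$ and near $\infty$. We set
\[
\mu(y)=\frac1{8\pi}\int(\partial_s\Phi)^2ds,\qquad
\xi_0(y)=2\int\log|y-y'|\,\mu(y')\,dy',
\]
and normalize $\int\mu\,dy=1$.

For small $\delta>0$ we construct vacuum data on $\R^3$ associated with the thin ring
\[
Q=\{|z|\le\delta,\ \tfrac12\le\rho\le R\}.
\]
Outside $Q$ they are induced by a static vacuum metric of mass $M=\delta+O(\delta^2)$ on the hypersurface $t_*=\delta\varphi$, where $t_*$ is the static time. Inside $Q$ the metric contains the short pulse $2\delta\,\Phi(z/\delta,\rho)\,\mathsf e$.

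\begin{remark}[Largeness of the data]
The curvature of the data is of size $\delta^{-1}$. The scale invariant quantity $M\|\mathrm{Riem}\|_{L^2}^2$ is comparable to $\iint(\partial_s^2\Phi)^2$, on which we impose no bound.
\end{remark}

The static region fixes the Bondi frames. On $\mathcal I^\pm$ we use the time
\[
w=\lim\,(\pm t_*-r-2M\log 2r),
\]
continued along the generators, and we write $m_\pm(w)$ for the Bondi mass. Thus $-w$ is the advanced time on $\mathcal I^-$, and both $m_\pm$ are nonincreasing. We say that $\mathcal I^\pm$ is \emph{regular up to} $w_1$ if $\cM$ has a smooth conformal boundary containing $(-\infty,w_1]\times S^2$.

\begin{MT}
For every $\epsilon\in(0,1)$ there are smooth complete vacuum data on $\R^3$, static outside a compact set and of ADM mass $M>0$, whose maximal development $(\cM,g)$ has the following properties.
\begin{enumerate}
\item It is future and past causally geodesically complete, and it contains no closed future or past trapped surface.
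\item It has no event horizons: there are complete timelike geodesics $\Gamma_\pm$ with $I^-(\Gamma_+)=I^+(\Gamma_-)=\cM$.
\item Both $\mathcal I^\pm$ are regular up to a time $w_1>M$, and $|m_\pm(w_1)|\le\epsilon M$.
\item The outgoing radiation satisfies
\[
m_+(-\epsilon M/2)-m_+(\epsilon M/2)\ge(1-\epsilon)M .
\]
\item The incoming radiation satisfies
\[
m_-(w-M/\epsilon)-m_-(w)\le\epsilon M\qquad\text{for all }w\le w_1.
\]
\end{enumerate}
In particular, the luminosity is at least $(1-\epsilon)/\epsilon$ at some retarded time.
\end{MT}

\begin{remark}[The frame and the scope of the result]
The spacetimes are axisymmetric and invariant under $z\mapsto-z$. The Bondi cuts share these symmetries and are shear free near spatial infinity. So the frame is the centre of mass frame, and the ADM and Bondi momenta vanish. The large luminosity is not an effect of boosting or supertranslating the observer. We make no claim about smoothness of the conformal boundary after $w_1$, nor about the spherically symmetric scalar model of \cite{CIMY}.
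\end{remark}

The Main Theorem follows from a formula for the radiation of an arbitrary seed. Define
\begin{equation}\label{Fpm}
\varphi_\pm=\pm\varphi-\xi_0,\qquad F_\pm(s,y)=\Phi(s-\varphi_\pm(y),\rho)\,\mathsf e,
\end{equation}
and, acting on Cartesian components,
\[
\cR f(s,p)=\frac1\pi\int_{\R^2}(\partial_sf)(s+2p\cdot y,y)\,dy .
\]
After a Fourier transform in $s$, the operator $\cR$ is a rescaled Fourier transform in $y$. Plancherel's theorem shows that it is an isometry of $L^2(\R^3)$. Since $|\mathsf e|^2=2$, the measures
\[
d\nu_\pm(s)=\frac1{16\pi}\Big(\int_{\R^2}|\cR\partial_sF_\pm|^2(s,p)\,dp\Big)ds
\]
are probability measures on $\R$.

\begin{theorem}\label{scat}
Fix a seed and $a\in\R$. For small $\delta$, the maximal development of the associated data has properties (1) and (2), and $\mathcal I^\pm$ are regular up to $a\delta$. Moreover
\[
\lim_{\delta\to0}\delta^{-1}m_\pm(a\delta)=\nu_\pm((a,\infty)).
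\]
\end{theorem}

\subsection{Notations}
We put $u=t-z$ and $v=t+z$, so that the Minkowski metric is $\eta=-du\,dv+|dy|^2$. For $u,v>0$ we put $\tau=\sqrt{uv}$. The indices $A,B$ refer to $y$, and $\langle t\rangle=1+|t|$. The letter $Z$ denotes any of the vector fields
\[
u\partial_u,\qquad v\partial_v,\qquad\partial_{y^A}.
\]
Constants may depend on the seed, on $a$ and on other parameters fixed before $\delta$. Estimates with any given number of derivatives are asserted for sufficiently small $\delta$. The symbol $O^*$ means $O$ up to a power of $|\log\delta|$, which may depend on the number of derivatives.

Raise all indices of a tensor with $\eta$, and consider a component with $i$ indices $u$ and $j$ indices $v$. We say that the tensor is $\cO(\alpha)$ if each such component and all its $Z$ derivatives are bounded by a multiple of $\alpha(u/v)^{(i-j)/2}$, with an extra factor $\tau$ when the number of transverse indices is odd. For a symmetric $2$-tensor this reads
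\begin{equation}\label{class}
k^{AB},k^{uv}\lesssim\alpha,\quad k^{uA}\lesssim\alpha u,\quad k^{vA}\lesssim\alpha v,\quad
k^{uu}\lesssim\alpha\frac uv,\quad k^{vv}\lesssim\alpha\frac vu .
\end{equation}
The class $\cO^*(\alpha)$ is defined likewise. Where $\tau$ is bounded, these classes are preserved by $\tau\partial$ and by contractions, and $\cO(\alpha)\otimes\cO(\alpha')\subset\cO(\alpha\alpha')$. They are invariant under boosts along the $z$ axis.

\subsection{Comments on the proof}
The proof has four steps.
\begin{itemize}
\item \underline{Step 1.} We solve the constraints with an exactly static exterior (Section \ref{sdata}).
\item \underline{Step 2.} We solve \eqref{eve} in the short pulse region, where $\tau$ is bounded. This region follows each pulse up to time $\delta^{-1}$ (Section \ref{spulse}).
\item \underline{Step 3.} We find a complete convex hypersurface on which the curvature is small, and prove that its future is complete (Section \ref{ssmall}).
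\item \underline{Step 4.} We compute the flux at null infinity and choose the seed (Section \ref{sscri}).
\end{itemize}

\subsubsection{Main features of the proof}
The shell argument does not apply because the two pulses do not focus where they meet. Each diffracts at distance $\delta^{-1}$, and in a frame boosted by $\delta^{-1}$ it is a smooth wave of amplitude $\delta$. The only effect of order one is the time delay $\delta\xi_0(y)$. The relation $\varphi_++\varphi_-=-2\xi_0$ is the shift of Dray and 't Hooft \cite{DH}. It allows the pulses to be flat after the collision and strongly curved before it.

We absorb the delay into the coordinates. The problem then becomes small in the boost invariant classes \eqref{class}. In these classes the components $k^{uu}$ and $k^{vv}$ would grow under the usual reduced equations. We remove the growth by adding multiples of the gauge condition, in the manner of constraint damping \cite{BFHR}.

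\subsubsection{Relation to earlier techniques}
Miao, Pei and Yu \cite{MPY} divided a semilinear short pulse Cauchy problem into a pulse region and a region behind it where a small data argument applies. We use the same division. Boosts were used to make short pulses small by Carruth \cite{Ca}. Formal solutions followed by energy estimates were used for short pulses by Reiterer and Trubowitz \cite{RT}. Step 1 is a variant of Brill's construction \cite{Br}. Step 3 adapts the Bel--Robinson method for the Milne model of Andersson and Moncrief \cite{AM}, in the Gaussian gauge used by Wang and Yuan \cite{WY}.

\section{Initial data}\label{sdata}
Let $\psi(\rho,z)$ be harmonic, and let $d\kappa=\omega$, where
\[
\omega=\rho(\psi_\rho^2-\psi_z^2)\,d\rho+2\rho\psi_\rho\psi_z\,dz .
\]
Then the Weyl metric
\[
g_*=-e^{2\psi}dt_*^2+e^{-2\psi}\big(e^{2\kappa}(d\rho^2+dz^2)+\rho^2d\vartheta^2\big)
\]
solves \eqref{eve}; see \cite[Chapter 20]{SK}. Extend $\varphi$ to an axisymmetric function on $\R^3$ that is even in $z$, independent of $z$ for $|z|\le1$, and constant near infinity. Put $S=\{t_*=\delta\varphi\}$. In this section all $O$ symbols include derivatives $D=(\partial_y,\delta\partial_z)$ of every order.

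\begin{proposition}\label{data}
For small $\delta$ there are smooth vacuum data $(\bar g,K)$ on $\R^3$, axisymmetric and even in $z$, with the following properties.
\begin{itemize}
\item Outside $Q$ they are induced on $S$ by $g_*$, where $\psi=\Delta^{-1}\sigma$, the function $\sigma$ is supported in $Q$, and
$\sigma=\frac12(\partial_s\Phi)^2(z/\delta,\rho)+O(\delta)$.
\item In $Q$ we have $K=O(\delta)$ and
$\bar g=(1-2\psi)(|dy|^2+dz^2)+2\delta\Phi(z/\delta,\rho)\mathsf e+O(\delta^2)$.
\end{itemize}
Replacing $\varphi$ by $-\varphi$ replaces $K$ by $-K$.
\end{proposition}

\begin{proof}
Let $\|f\|_n^2=\delta^{-1}\sum_{j\le n}\int_Q|D^jf|^2$. For $n\ge2$ this is an algebra norm, uniformly in $\delta$. Let $X^n$ be the space of axisymmetric functions in $H^n(\R^3)$ that are even in $z$ and supported in $Q$. Let $\sigma$ range over a bounded subset of $X^n$, $n\ge5$. Taking the Fourier transform in $y$, we have
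\[
\hat\psi(q,z)=-\frac1{2|q|}\int e^{-|q||z-z'|}\hat\sigma(q,z')\,dz'.
\]
Hence $|\psi|\lesssim\delta$ and, for $j\le n$,
\begin{equation}\label{psi}
\sup_z\|D^j\nabla\psi(\cdot,z)\|_{L^2(\R^2)}\lesssim\delta,\qquad
\|D^j\nabla^2\psi\|_{L^2(\R^3)}\lesssim\delta^{1/2}.
\end{equation}

The form $d\omega=2\rho\psi_z\sigma\,d\rho\wedge dz$ has integral zero, by parity. So outside $Q$ the form $\omega$ has a primitive $\kappa$, which vanishes on the axis and at infinity. We extend $\kappa$ into $Q$ in two ways, to avoid a loss of derivatives. Let $\theta_0(\rho)$ be smooth, equal to $0$ for $\rho\le\frac12$ and to $1$ for $\rho\ge R$. Set
\[
\kappa_2=\int_0^\rho\omega_\rho\,d\rho'-\theta_0\int_0^\infty\omega_\rho\,d\rho',\qquad
\kappa_1=\kappa_2(\rho,\delta)-\int_z^\delta\omega_z\,dz'.
\]
Both are even in $z$ and equal $\kappa$ outside $Q$. By \eqref{psi},
\[
\|\kappa_i\|_n\lesssim\delta^2,\qquad
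\|\nabla\omega\|_n+\|\nabla\kappa_i\|_n+\|\partial_z^2\kappa_1\|_n+\|\partial_\rho^2\kappa_2\|_n\lesssim\delta .
\]
Near $Q$ define $\bar g=e^{2a_1}d\rho^2+e^{2a_2}dz^2+e^{2a_3}d\vartheta^2$ by
\[
e^{2a_1}=e^{2(\kappa_1-\psi-\delta\Phi)}-\delta^2e^{2\psi}\varphi'^2,\quad
a_2=\kappa_2-\psi,\quad a_3=\log\rho-\psi+\delta\Phi,
\]
where $\Phi=\Phi(z/\delta,\rho)$. Outside $Q$ this is the metric induced on $S$.

\emph{The momentum constraint.} Outside $Q$, the second fundamental form of $S$ is $\delta$ times a smooth function of $\rho,\delta,\psi,\nabla\psi,\kappa,\omega$. Use this expression in $Q$ as well, with $\kappa_1$ for $\kappa$, and call it $K'$. Then $P=-\mathrm{div}(K'-(\mathrm{tr}K')\bar g)$ is supported in $Q$, and $\|P\|_n\lesssim\delta$. The component $P_\rho$ is even in $z$, $P_z$ is odd, and $P_\vartheta=0$. Add $\pi_2$ and $\pi_3$ to the mixed $zz$ and $\vartheta\vartheta$ components of $K'-(\mathrm{tr}K')\bar g$. The constraint becomes
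\[
-\pi_2\partial_\rho a_2-\pi_3\partial_\rho a_3=P_\rho,\qquad
\partial_z\pi_2+\pi_2\partial_za_1+(\pi_2-\pi_3)\partial_za_3=P_z .
\]
Since $\partial_\rho a_3=\rho^{-1}+O(\delta)$, the first equation determines $\pi_3$. The second is then a linear ODE for $\pi_2$, with bounded odd coefficient and odd source. The solution vanishing for $z\ge\delta$ is even, so it is supported in $Q$. This defines $K$, with $\|K\|_n\lesssim\delta$.

\emph{The Hamiltonian constraint.} The scalar curvature of $\bar g$ is given by
\begin{align*}
-\tfrac12\bar R={}&e^{-2a_2}\big[(a_1+a_3)_{zz}+a_{1,z}^2+a_{3,z}^2+a_{1,z}a_{3,z}-a_{2,z}(a_1+a_3)_z\big]\\
&+e^{-2a_1}\big[(a_2+a_3)_{\rho\rho}+a_{2,\rho}^2+a_{3,\rho}^2+a_{2,\rho}a_{3,\rho}-a_{1,\rho}(a_2+a_3)_\rho\big].
\end{align*}
The terms $\pm\delta\Phi$ cancel in $a_1+a_3$, and the only second derivatives of the $\kappa_i$ that occur are the two estimated above. Therefore $-\frac12\bar R=(\partial_s\Phi)^2-2\sigma$, up to a term of norm $\lesssim\delta$. The constraint takes the form
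\[
\sigma=\tfrac12(\partial_s\Phi)^2+\delta\,\mathcal P(\sigma).
\]
The function $\mathcal P(\sigma)$ vanishes outside $Q$, where the constraints already hold. The estimates above, applied also to differences, show that $\mathcal P$ is bounded and Lipschitz on bounded subsets of $X^n$, uniformly in $\delta$. The contraction principle gives a solution in $X^5$.

For $n>5$, the top order part of $D^n\mathcal P(\sigma)$ is linear in $D^n\sigma$, with an $L^2$ operator norm independent of $n$. The other terms are bounded in terms of $\|\sigma\|_{n-1}$. By induction on $n$, the iterates are bounded in every $X^n$, for one range of $\delta$. The last assertion is clear from the construction.
\end{proof}

The ADM mass is $M=\frac1{4\pi}\int\sigma=\delta+O(\delta^2)$. By the formula for $\hat\psi$, all ordinary derivatives of $\psi$ are $O(\delta)$ where $|z|\ge\delta$ or $\rho\ge R+\frac12$. There all derivatives of $\kappa$ are $O(\delta^2)$. For large $r$ these functions are analytic in $1/r$ and the angles, and the symmetries give
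\begin{equation}\label{far}
\psi=-M/r+O(\delta r^{-3}),\qquad\kappa=O(\delta^2r^{-2}).
\end{equation}

By the last assertion of Proposition \ref{data}, it suffices to study the future development. Adding a constant to $\varphi$ translates $w$ and $\nu_+$ consistently. So in the proof of Theorem \ref{scat} we may assume that $\varphi_+\ge10$ for $|y|\le R+6$.

\section{Short pulse region}\label{spulse}
From now on the static coordinates are denoted by $(t_*,y_*,z)$. For $t\ge\delta$ and bounded $y$, we define new coordinates by $t_*=t+\xi$ and $y_*=y+\zeta$, where
\[
\xi(t,y)=2M\log2t+2\int_t^\infty\Big(\psi(y,s)+\frac Ms\Big)ds,\qquad
\zeta(t,y)=-\int_t^\infty\nabla_y\xi\,ds .
\]
Thus $\partial_t\xi=-2\psi(y,t)$ and $\partial_t\zeta=\nabla_y\xi$. Equivalently,
\[
\xi=\frac1{2\pi}\int\log\Big(t-z'+\sqrt{(t-z')^2+|y-y'|^2}\Big)\sigma(y',z')\,dy'dz' .
\]
Hence $\xi=\delta\xi_0+O(\delta^2)$ for $t\lesssim\delta$, and near $Q$ the slice $S$ is a graph $t=\delta\varphi_+(y)+O(\delta^2)$.

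Fix $T\ge2$, and let $\cD$ be the part of
\[
\{u,v>\delta,\ \tau\le T,\ |y|<\tau+R+5\}
\]
in the future of $S$. On $\cD$ we have $t\ge9\delta$. Put $\cD_0=\cD\cap\{|z|\le t/2,\ |y|\le R+2\}$.

The pulse moving in the direction $+z$ will be described by the tensor $H$ on $\{v>0\}$ with $H^{v\mu}=0$ and
\begin{equation}\label{H}
H^{AB}=\frac1{\pi v}\int(\partial_sF_+^{AB})\Big(u-\frac{|y-y'|^2}v,\,y'\Big)dy' .
\end{equation}
The components $H^{uA}$ and $H^{uu}$ are obtained by integrating $\partial_\mu H^{\mu\nu}=0$ from $u=0$. The tensor $H$ is trace free and solves $\Box H=0$, so it solves the linearized vacuum equations. It is supported in $\{u\ge9,\ |y|\le\tau+R\}$.

In polar coordinates around $y$, \eqref{H} is the integral over $s\le u$ of the mean of $\partial_sF_+^{AB}(s,\cdot)$ on the circle of squared radius $(u-s)v$. Such means are smooth in the squared radius. Hence $H^{AB}$ is smooth up to $v=0$, where it equals $F_+^{AB}$, and $H=\cO(1)$ for $\tau\le T$. Let $H_\delta=\cO(\delta)$ be the pull-back of $\delta H$ by the boost $(u,v)\mapsto(u/\delta,\delta v)$.

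\begin{proposition}\label{pulse}
For small $\delta$ the data have a smooth vacuum development $g$ on $\cD$, with the following properties.
\begin{itemize}
\item[(a)] $g-\eta=\cO^*(\delta)$. Moreover $g=g_*$ outside the causal future $\cJ$ of $\cD_0$, and $\cJ\subset\{u,v\ge3\delta,\ |y|\le\tau+R+3\}$.
\item[(b)] $g-\eta=H_\delta+\cO^*(\delta u)$ where $v\ge1$ and $\tau\ge1$.
\end{itemize}
\end{proposition}

\subsection{The background metric}
Consider the part of $\cD$ where $|z|\ge t/4$ or $|y|\ge R+1$. There the components of $h=g_*-\eta$ in the coordinates $(t,y,z)$ are $O(\delta\langle t\rangle^{-1})$. The choice of $\xi$ and $\zeta$ gives
\begin{gather*}
h_{tz}=h_{zA}=0,\qquad h_{tA}=O(\delta^2\langle t\rangle^{-2}),\\
h_{tt}+h_{zz}=4\big(\psi(y,t)-\psi(y,z)\big)+O(\delta^2\langle t\rangle^{-2}).
\end{gather*}
These error bounds persist under $\partial_y$, $\langle t\rangle\partial_t$ and $\langle t\rangle\partial_z$. The function $\psi$ is even in $z$, and $t-|z|=\min(u,v)\ge\delta$. Therefore $h_{uu},h_{vv},h_{uA},h_{vA}$ and their $Z$ derivatives are $O(\delta\min(u,v)\langle t\rangle^{-2})$. It follows that $h=\cO(\delta\langle t\rangle^{-1})$.

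Choose a cutoff $\theta(z/t,y)$ that is supported in $\{|z|\le t/2,\ |y|\le R+2\}$ and equals $1$ on $\{|z|\le t/4,\ |y|\le R+1\}$. Define on $\cD$, componentwise,
\[
g_0=\eta+(1-\theta)\,h(t,y,z)+\theta\,h(t,y,t).
\]
Then $g_0=g_*$ outside $\cD_0$. On $\cD_0$ we have $u\sim v\sim t\lesssim1$, and $\partial_y^I\partial_{t,z}^jg_0=O(\delta t^{1-j})$ for $j\ge1$. Consequently
\begin{equation}\label{g0}
g_0-\eta=\cO(\delta\langle t\rangle^{-1}),\qquad
Z^I\big(\tau^2\mathrm{Ric}(g_0)_{\mu\nu}\big)=O(\delta t)\,\mathbf 1_{\cD_0}.
\end{equation}

\subsection{The reduced equations}
Let $\fg^{\mu\nu}=(\det g/\det\eta)^{1/2}g^{\mu\nu}$, and define $\fg_0$ in the same way. Put $k=\fg-\fg_0$ and $C^\nu=\partial_\mu k^{\mu\nu}$. By \cite[\S96]{LL}, a positive multiple of the Einstein tensor is
\[
\mathcal G^{\mu\nu}=\partial_\alpha\partial_\beta\big(\fg^{\mu\nu}\fg^{\alpha\beta}-\fg^{\mu\alpha}\fg^{\nu\beta}\big)+q^{\mu\nu}(\fg)(\partial\fg,\partial\fg),
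\]
where $q$ is a Lorentz covariant quadratic form. We solve
\begin{equation}\label{red}
\mathcal G^{\mu\nu}+\fg^{\mu\alpha}\partial_\alpha C^\nu+\fg^{\nu\alpha}\partial_\alpha C^\mu-\fg^{\mu\nu}\partial_\alpha C^\alpha
=\frac4vC^u\,(\partial_u\otimes\partial_u)^{\mu\nu}+\frac4uC^v\,(\partial_v\otimes\partial_v)^{\mu\nu}.
\end{equation}
The principal part is $\fg^{\alpha\beta}\partial_\alpha\partial_\beta k^{\mu\nu}$. By the Bianchi identity, $C$ satisfies a linear homogeneous wave equation. If $C=0$ on $S$, the constraints give $\partial C=0$ on $S$. Then $C\equiv0$, and $g$ solves \eqref{eve}.

We write \eqref{red} as
\begin{equation}\label{red2}
\tau^2Lk=f_0+\mathcal N(k),\qquad f_0=-\tau^2\mathcal G(\fg_0),
\end{equation}
where $L$ is the linearization at $\eta$. With $\Box=-4\partial_u\partial_v+\Delta_y$, we have $(Lk)^{\mu\nu}=\Box k^{\mu\nu}$ except in two components, where
\begin{equation}\label{damp}
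\begin{aligned}
v(Lk)^{uu}&=\Box(vk^{uu})-4(\partial_vk^{uv}+\partial_Ak^{uA}),\\
u(Lk)^{vv}&=\Box(uk^{vv})-4(\partial_uk^{uv}+\partial_Ak^{vA}).
\end{aligned}
\end{equation}
Each term of $\mathcal N$ is a covariant expression with two derivatives and a factor $\tau^2$. It vanishes for $k=0$ and is at least quadratic in $(\fg_0-\eta^{-1},k)$. Hence, for $k,k'=\cO^*(\delta)$,
\begin{equation}\label{lip}
k-k'=\cO^*(\alpha)\quad\Longrightarrow\quad\mathcal N(k)-\mathcal N(k')=\cO^*(\delta\alpha).
\end{equation}

\subsection{The collision}
On $S$ we take the lapse and shift of $g_0$, and choose their time derivatives so that $C=0$. By Proposition \ref{data}, the metric $\bar g$ differs from the one induced by $g_0$ by $2\delta\Phi\mathsf e+O(\delta^2)$. Both second fundamental forms are $O(\delta)$. So on $S$ we have $k^{AB}=-2\delta\Phi\mathsf e^{AB}+O(\delta^2)$, the other components are $O(\delta^2)$, and $\partial_tk=O(\delta)$. These data are supported in $\cD_0$.

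Write $S=\{t=t_S(y)\}$, and use the variables $(t-t_S(y))/\delta$, $z/\delta$ and $y$. Then \eqref{red} is a symmetric hyperbolic system for $k/\delta$, $\partial_tk$, $\partial_zk$ and $\partial_yk$. Its coefficients and data differ by $O(\delta)$ in $C^\infty$ from those of a linear system in the first two variables, in which $k^{AB}$ solves the free wave equation. By Cauchy stability and d'Alembert's formula, for any fixed $C_1$ the solution exists for $t\le3C_1\delta$, and
\begin{equation}\label{coll}
k^{AB}=-\delta F_+^{AB}(u/\delta,y)-\delta F_+^{AB}(v/\delta,y)+O(\delta^2).
\end{equation}
All other components are $O(\delta^2)$, and these bounds include $Z$ derivatives. Call this solution $k_{\rm loc}$. It is $\cO(\delta)$.

Take $C_1$ so large that $S$ lies below $t=C_1\delta$ in the region considered. Let $\chi(t)$ be a cutoff at scale $\delta$, equal to $0$ for $t\le C_1\delta$ and to $1$ for $t\ge2C_1\delta$.

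\subsection{Linear estimates}
\begin{lemma}\label{lin}
Let $\alpha(u,v)>0$ be nondecreasing in both variables. Let $f$ be supported where $u,v\ge\delta$ and $y$ is bounded, with $Z^I(uvf)=O^*(\alpha)$ for all $I$. Then the forward solution of $\Box\phi=f$ satisfies $Z^I\phi=O^*(\alpha)$ for $\tau\le T$.
\end{lemma}

\begin{proof}
After a Fourier transform in $y$, the Riemann function is $J_0(|q|\sqrt{(u-u')(v-v')})$, which is bounded by $1$. Thus
\[
\|\phi(u,v)\|_{H^n_y}\le\frac14\int_\delta^u\!\!\int_\delta^v\|f\|_{H^n_y}\,dv'du'=O^*(\alpha).
\]
We have $\Box(u\partial_u\phi)=u\partial_uf+f-\Delta_y\phi$, and similarly for $v\partial_v$. Since $uv\le T^2$, the claim follows by induction.
\end{proof}

Consequently the forward solution operator of $\tau^2L$ preserves $\cO^*(\alpha)$ for constant $\alpha$. Indeed, apply the lemma with weight $\alpha$ to $k^{AB}$ and $k^{uv}$, with weight $\alpha u$ to $k^{uA}$, and with weight $\alpha v$ to $k^{vA}$. Then use \eqref{damp}, with weight $\alpha u$ for $vk^{uu}$ and weight $\alpha v$ for $uk^{vv}$.

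\subsection{Existence}
We prove part (a). Write $k=(1-\chi)k_{\rm loc}+k'$. Then $k'$ must vanish for $t\le C_1\delta$ and solve
\[
\tau^2Lk'=f+\mathcal N'(k').
\]
Here $f=\cO(\delta)$ vanishes for $t\le C_1\delta$, and $\mathcal N'$ vanishes at $0$ and satisfies \eqref{lip}. The Picard iterates $k'_j$, starting from $0$, are $\cO^*(\delta)$. They are supported in the flat causal future of the support of $f$, and they solve the equation up to an error $\cO^*(\delta^{j+1})$.

To estimate $k'-k'_j$, use the time $\ell=\log\tau$ and the rapidity $\varrho=\frac12\log(v/u)$. Then
\[
\tau^2\Box=-\partial_\ell^2+\partial_\varrho^2+\tau^2\Delta_y .
\]
Let $U$ consist of the components of $k'-k'_j$, each divided by the power of $u/v$ in the definition of $\cO$. The unknowns $(U,\partial_\ell U,\partial_\varrho U,\tau\partial_yU)$ solve a quasilinear symmetric hyperbolic system with zero data. Its coefficients have bounded derivatives of all orders, uniformly in $\delta$ and $\tau\le T$. The time interval has length at most $\log(T/\delta)$.

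As long as the $H^n$ norm of these unknowns in $(\varrho,y)$ is at most $\delta^5$, with $n\ge5$, the energy estimate and Gronwall's inequality bound it by $\delta^{j-C_n}$. The exponent $C_n$ does not depend on $j$. We take $j\ge C_n+10$, and a continuity argument gives the solution up to $\tau=T$. Smoothness follows from persistence of regularity. Since $\tau\ge\delta$ and $n$ is arbitrary, $k=\cO^*(\delta)$.

During this argument, causal curves satisfy
\[
|d\varrho|\le(1+O^*(\delta))\,d\ell,\qquad|dy|\le(1+O^*(\delta))\,d\tau .
\]
So $u$ and $v$ can decrease along them only by a factor $1-o(1)$. This proves the assertion about $\cJ$. It also shows that the solution vanishes near the lateral boundary of $\cD$, which therefore plays no role.

\subsection{Improved estimates after the collision}
We prove part (b). We may restrict to $u\le T^2$, which contains the past of the set in question. All bounds below include $Z$ derivatives. Put
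\[
k_1^{AB}=k^{AB}+H_\delta^{AB}+\delta F_+^{AB}(v/\delta,y).
\]
By \eqref{coll}, this is $O(\delta^2)$ where $\chi$ is not constant. The wave operator applied to the last term, multiplied by $uv$, is $O(\delta^2u)$. Moreover $\mathcal N(k)=\cO^*(\delta^2)$, and $\delta^2\le\delta u$. Using \eqref{g0} and \eqref{red2}, we obtain
\[
uv\,\Box(\chi k_1^{AB}),\ uv\,\Box(\chi k^{uv})=O^*(\delta u),\qquad
uv\,\Box(\chi k^{vA})=O^*(\delta u+\delta^2v).
\]
Lemma \ref{lin} gives the same bounds for $\chi k_1^{AB}$, $\chi k^{uv}$ and $\chi k^{vA}$. Inserting them in \eqref{damp}, we find $uv\,\Box(\chi uk^{vv})=O^*(\delta uv)$, and hence $\chi k^{vv}=O^*(\delta v)$.

For $v\ge1$, these are the bounds \eqref{class} for $k+H_\delta$ with $\alpha=\delta u$, in all components except $uA$ and $uu$. The tensor $k+H_\delta$ is divergence free and vanishes at $u=\delta$. Integrating in $u$ gives
\[
(k+H_\delta)^{uA}=O^*(\delta u^2),\qquad(k+H_\delta)^{uu}=O^*(\delta u^2/v).
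\]
Thus $k=-H_\delta+\cO^*(\delta u)$. Finally, $H_\delta$ is trace free, and $\langle t\rangle^{-1}\lesssim u$ for $\tau\ge1$. With \eqref{g0}, this completes the proof of Proposition \ref{pulse}.

\section{Small curvature region}\label{ssmall}

\subsection{The future of a convex hypersurface}
\begin{proposition}\label{milne}
Let $(\Sigma,\gamma_0)$ be a complete $3$-manifold of bounded geometry, and let $C_0\ge1$. There is $\epsilon_0>0$ with the following property. Let $(\bar g,K)$ be vacuum data with bounded derivatives of all orders and with spacetime curvature in $H^\infty(\Sigma)$. Assume that
\[
C_0^{-1}\gamma_0\le\bar g\le C_0\gamma_0,\qquad C_0^{-1}\bar g\le K\le C_0\bar g,\qquad
\sum_{j\le3}|\nabla^jK|\le C_0,
\]
and that the $H^3$ norm of the spacetime curvature is at most $\epsilon_0$. Then the future development is $[0,\infty)\times\Sigma$, with a metric $-ds^2+\bar g_s$ such that $\bar g_s\sim(1+s)^2\gamma_0$ and $\partial_s\bar g_s>0$. It is future causally geodesically complete.
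\end{proposition}

\begin{proof}
Use Gaussian normal coordinates, and put
\[
\ell=\log(1+s),\qquad\gamma=(1+s)^{-2}\bar g_s,\qquad\Theta=(1+s)K-I,
\]
where $K$ is viewed as an endomorphism. Let $W=(E,B)$ be the electric and magnetic parts of the curvature in a parallel orthonormal frame, multiplied by $(1+s)^2$. Norms and spatial derivatives refer to $\gamma$, and a dot denotes $\partial_\ell$ in the frame. We have $\partial_\ell\gamma=2\gamma\Theta$. The Riccati and Bianchi equations read
\begin{gather*}
\dot\Theta=-\Theta-\Theta^2-E,\\
\dot E=-E+\mathrm{curl}\,B+\Theta*W,\qquad\dot B=-B-\mathrm{curl}\,E+\Theta*W.
\end{gather*}
For a tensor $V$, the commutator of the dot with $\nabla$ is $\Theta*\nabla V+\nabla\Theta*V$. The curvature of $\gamma$ has the form $(I+\Theta)*(I+\Theta)+E$.

Let $\mathcal E_j=\|\nabla^jW\|_{L^2}$ and $\mathcal E=\sum_{j\le3}\mathcal E_j$. As bootstrap assumptions, suppose that $\mathcal E\le\epsilon_0^{1/2}e^{-\ell/2}$ and that $\gamma$ is equivalent to $\gamma_0$ with a large fixed constant. By Kato's inequality $|\nabla|V||\le|\nabla V|$, the Sobolev inequalities on the unit balls of $\gamma_0$ hold uniformly for tensors. So $|W|+|\nabla W|\lesssim\epsilon_0^{1/2}e^{-\ell/2}$.

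The eigenvalues of $\Theta$ start in $[-1+C_0^{-1},C_0]$. For small $\epsilon_0$, comparison with the ODE $\dot x=-x-x^2$ gives
\[
I+\Theta>0,\qquad|\Theta|\le Ce^{-\ell/2},
\]
with $C$ depending only on $C_0$. This improves the assumption on $\gamma$.

Next differentiate the Riccati equation. Each $\nabla^j\Theta$ satisfies a linear ODE with damping coefficient $1$, up to an integrable perturbation. We estimate first $\nabla\Theta$ in $L^\infty$, and then $\nabla^2\Theta$ and $\nabla^3\Theta$ in $L^2$ of unit balls. The sources are $\nabla^jE$, $\nabla\Theta*\nabla\Theta$ and $\nabla\Theta*\nabla^2\Theta$. All these norms are therefore $\lesssim e^{-\ell/2}$.

Now commute the Bianchi equations with $\nabla^j$ for $j\le3$. The curl terms cancel in the energy identity. In a product $\nabla^i\Theta*\nabla^{j-i}W$, one factor has at most one derivative. We bound that factor in $L^\infty$ on each ball and sum over a locally finite cover. The commutator $[\nabla^j,\mathrm{curl}]$ has order $j-1$, and its variable coefficients are handled in the same way. Hence
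\[
\frac{d\mathcal E_j}{d\ell}\le-\mathcal E_j+C\sum_{i<j}\mathcal E_i+Ce^{-\ell/2}\mathcal E .
\]
Summing with rapidly decreasing weights in $j$, we get $\mathcal E\lesssim\epsilon_0e^{-3\ell/4}$. This closes the bootstrap.

The higher derivatives satisfy linear estimates at top order, so they remain bounded on finite intervals. Together with $\gamma\sim\gamma_0$, this shows that the slices have bounded geometry. The local existence theorem then continues the solution for all $s$.

The slices are complete and uniformly equivalent on finite intervals. So $s\to\infty$ along every future inextendible causal curve. Along a causal geodesic $d^2s/d\lambda^2\le0$, where $\lambda$ is the affine parameter, because $\partial_s\bar g_s>0$. Hence $\lambda$ is unbounded.
\end{proof}

\subsection{Outer coordinates}
For $t\ge1$ we change coordinates once more, keeping the same letters, so that
\[
t_*=t+2M\log2t,\qquad y_*=y .
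\]
These coordinates are defined for all $y$. On $\cD$ they differ from the previous ones by $O(\delta t^{-2})$ in $t$ and by $O(\delta t^{-1})$ in $y$. For $\tau\ge1$, this change is $\cO(\delta/t)$. Thus the estimates of Proposition \ref{pulse} still hold there, and
\[
\cJ\subset\{u,v\ge2\delta,\ |y|\le\tau+R+4\}.
\]

Put $w=t-r$ and $x=1/r$. For bounded $w$ and small $x$, the metric $x^2g_*$ is analytic in $w$, $x$ and the angles, across $x=0$. In these variables
\begin{equation}\label{conf}
x^2(g_*-\eta)=O(\delta)\quad\text{in }C^\infty .
\end{equation}
This follows from \eqref{far}. The only term that could be singular is the coefficient of $dr^2=x^{-4}dx^2$ in $g_*-\eta$. It equals $-4\psi-4M/t+O(\delta x^2)$, which is $O(\delta x^2)$. On $x=0$ the function $w$ is the Bondi time of the introduction. There the news vanishes and the Bondi mass is $M$.

\subsection{Geodesic completeness}
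Put $c=R+5$, fix any $b\ge c+2$, and let
\[
\Sigma=\{(\tau+c)^2-|y|^2=b^2,\ u,v>0\}.
\]
This is a graph over $\R^3$. Points of $\cJ$ on or below $\Sigma$ have $\tau\le b^2/2$. We apply Proposition \ref{pulse} with $T=b^2$, and extend $g$ by $g_*$ outside $\cJ$. This defines a vacuum metric on the whole region between $S$ and $\Sigma$, and slightly beyond. The part of $\cJ$ in this region is compact.

Parametrize $\Sigma$ by $\tau=b\cosh\alpha-c$ and $|y|=b\sinh\alpha$. The metric induced by $\eta$ is
\[
\gamma_0=b^2(d\alpha^2+\sinh^2\alpha\,d\vartheta^2)+\tau^2d\varrho^2 .
\]
It is complete and has bounded geometry. The principal curvatures are $1/b$, $1/b$ and $\cosh\alpha/\tau$. They are bounded above and below by positive constants, and the second fundamental form has bounded derivatives. We measure $g-\eta$ and its derivatives in frames adapted to the flat unit normal $n$.

Near $\Sigma\cap\cJ$ we have $2\le\tau\le T$, and $n$ is bounded in the frame $(u\partial_u,v\partial_v,\partial_y)$. So all derivatives of $g-\eta$ are $O^*(\delta)$. This part of $\Sigma$ has volume $O(|\log\delta|)$.

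On the rest of $\Sigma$ the metric is static, and for bounded $r$ it is $O(\delta)$ close to $\eta$ in $C^\infty$. For large $r$ we use
\[
t^2-r^2=b^2-c^2-2c\tau,\qquad n^t=t\cosh\alpha/\tau .
\]
The first identity shows that $w$ is bounded. The position vector $X$ satisfies $\eta(n,X)=c\cosh\alpha-b$, while $wn^t=-c\cosh\alpha+O(1)$. Since $r(\partial_t+\partial_r)=X-w\partial_t$, it follows that
\[
\eta\big(n,r(\partial_t+\partial_r)\big)=O(1),\qquad\eta\big(n,r^{-1}(\partial_t-\partial_r)\big)=O(1).
\]
Hence $n$ is bounded in the frame consisting of $x$ times the coordinate fields of \eqref{conf}. So all derivatives of $g-\eta$ are $O(\delta)$. Those of the curvature are $O(\delta r^{-3})$, because the Weyl tensor of $x^2g_*$ vanishes at $x=0$. The volume of $\Sigma\cap\{r\le r_0\}$ is $O(r_0^2)$.

Altogether, the curvature on $\Sigma$ is $O^*(\delta)$ in every $H^j$, and Proposition \ref{milne} applies for small $\delta$. We attach the future of $\Sigma$ to the region below it.

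The result is a development of $S$. Indeed, a past directed causal curve starting above $\Sigma$ reaches $\Sigma$. Below $\Sigma$ it leaves $\cJ$, where $\tau$ is a time function, and does not return. It then reaches $S$ in the static region.

A future directed causal geodesic that enters $\cJ$ reaches $\Sigma$, and any geodesic that reaches $\Sigma$ is complete. A geodesic that does neither stays in the static region with $t_*\to\infty$. It is complete because its Killing energy is conserved. The same holds in the past, so the development is geodesically complete and therefore maximal. Penrose's theorem \cite{Pe} excludes closed trapped surfaces in both time directions. This proves (1).

Since $\int ds/(1+s)=\infty$, every point above $\Sigma$ lies in the past of any normal geodesic $\Gamma_+$ of $\Sigma$. Every other point lies in the past of a point above $\Sigma$: pass to the future of $S$, and then follow $\partial_{t_*}$ until reaching $\cJ$ or $\Sigma$. This proves (2).

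\section{Radiation at null infinity}\label{sscri}

\subsection{Conformal Cauchy stability}
We use the following result of Friedrich \cite{F1,F2}. Let $\tilde g=\Omega^2g$, and let $\mathsf W$ be the Weyl tensor of $\tilde g$ divided by $\Omega$. In a suitable gauge, \eqref{eve} is equivalent to a symmetric hyperbolic system, regular at $\Omega=0$, for a frame, the connection, the Schouten tensor, $\mathsf W$, and $\Omega$ with its derivatives. The constraints propagate. The field $\mathsf W$ satisfies the linear symmetric hyperbolic system coming from $\tilde\nabla^\alpha\mathsf W_{\alpha\beta\gamma\delta}=0$. In particular, solutions depend continuously on their data on compact subsets of a domain of dependence.

By the reflection symmetry it suffices to study the northern hemisphere. We take $\Omega=1/v$ and the coordinates
\[
\tilde u=u-|y|^2/v,\qquad\tilde v=-1/v,\qquad p=y/v .
\]
Then $\Omega^2\eta=-d\tilde u\,d\tilde v+|dp|^2$, and null infinity is the plane $\tilde v=0$. On it the round metric is $4|dp|^2/(1+|p|^2)^2$, and $w=\tilde u/(1+|p|^2)$. The northern hemisphere is $|p|\le1$. The boost $(u,v)\mapsto(\Lambda u,v/\Lambda)$ acts on $(\tilde u,\tilde v,p)$ as the dilation by $\Lambda$.

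Fix $Y\ge2$. We cover the hemisphere by patches of two kinds, each described in its own boosted coordinates:
\begin{itemize}
\item the \emph{cap} $|p|\le Y$, with $\Lambda=\delta^{-1}$;
\item the \emph{annuli} $1\le|p|\le2$, with $\Lambda=2^j$ and $2\le\Lambda\le2/(Y\delta)$.
\end{itemize}
In each patch, $w\le a\delta$ implies $\tilde u\le2|a|$.

Points with $u,v\ge0$ and $|y|\le\tau+c$ satisfy $\tilde u\ge-2c|p|$. This follows from $\tau^2=\tilde uv+|y|^2$. So we can choose $C_2>2|a|$ such that, for $p$ within distance $1$ of the patch, the region $\tilde u\le-C_2+1$ is static and lies below $\Sigma$. Let $\Pi$ be the part of the spacelike plane
\[
\tilde v=-\beta(\tilde u+C_2+1)
\]
in a small neighbourhood of the flat causal past of $\{\tilde v=0,\ |\tilde u|\le C_2,\ p\text{ in the patch}\}$. Here $\beta>0$ is small and fixed. Then $p$ stays within distance $\frac12$ of the patch on $\Pi$.

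On $\Pi\cap\cJ$ we have $v\sim\beta^{-1}$, and $\tau$ and $y$ are bounded. Moreover $\tau\ge2$ and $u$ is bounded below. For the cap this holds because $u\ge2$ on $\cJ$, and for the annuli because $|p|\ge\frac12$. We choose $b$ so large that $\Pi$ lies below $\Sigma$. For the annuli, none of these choices depends on $Y$.

Near $\Pi\cap\cJ$ the fields $Z$ are nondegenerate, and the unboosted coordinate $u$ is comparable to $\Lambda^{-1}$. By Proposition \ref{pulse}(b),
\begin{equation}\label{onPi}
g-\eta=H_\delta+O^*(\delta/\Lambda)\quad\text{in }C^\infty .
\end{equation}
Here $H_\delta=O(\delta)$, and for the cap $H_\delta=\delta H$. On the static part of $\Pi$ we dilate \eqref{conf}. There $\tilde g$ is $O(\delta)$ close to the flat metric, and $\mathsf W=O(\delta/\Lambda)$. Thus the conformal data on $\Pi$ tend to the flat data, uniformly over the patches, and
\begin{equation}\label{Wb}
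\|\mathsf W\|_{C^n(\Pi)}\lesssim\delta+\delta^{3/4}\Lambda^{-1}.
\end{equation}
The metric is also close to flat in the part of the future of $\Pi$ below $\Sigma$, by the same estimates. So $\tilde v+\beta\tilde u$ increases along causal curves from $\Pi$ until they cross $\Sigma$, and the physical part of $\Pi$ is acausal in $\cM$.

By Cauchy stability and geometric uniqueness, $\cM$ has a smooth conformal boundary over each patch for $\tilde u\le C_2$. Its geometry tends to the flat one as $\delta\to0$. The extensions agree on overlaps, by local uniqueness of conformal boundaries \cite{Chr}. Hence $\mathcal I^+$ is regular up to $a\delta$. The linear equation for $\mathsf W$ propagates \eqref{Wb} to the boundary.

\subsection{The energy flux}
In a patch, rescale the Bondi time by $\Lambda$ and the sphere metric by $\Lambda^2$. The resulting Bondi frame is given explicitly in the static region. It is continued along the generators by ODEs, so it converges to its flat counterpart with the geometry. The time derivative of the news is $-2$ times the radiative component of $\mathsf W$ in this frame, and the news vanishes initially. By \eqref{loss}, the energy flux in the original frame is $\Lambda$ times the flux in the rescaled frame.

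By \eqref{Wb}, the total flux through the annuli for $w\le a\delta$ is therefore bounded by
\begin{equation}\label{ann}
C\sum_\Lambda\Lambda\big(\delta^2+\delta^{3/2}\Lambda^{-2}\big)\le C\big(\delta/Y+\delta^{3/2}\big),
\end{equation}
with $C$ independent of $Y$.

For the cap, \eqref{onPi} shows that $\mathsf W/\delta$ converges on $\Pi$ to the rescaled linearized Weyl tensor of $H$. By the linear equation for $\mathsf W$, it converges up to the boundary. The rescaled Bondi time tends to $\tilde u$, and the sphere metric tends to $4|dp|^2$. The corresponding radius is $v/2$.

Since $H(\partial_u,\cdot)=0$, the linearized curvature component with two slots $\partial_u$ and two transverse slots is $-\frac12\partial_u^2H_{AB}$. By \eqref{H}, we have $vH_{AB}\to\cR F_{+AB}(\tilde u,p)$ as $v\to\infty$ at fixed $(\tilde u,p)$. Hence the rescaled news, in an orthonormal frame, is $\frac\delta2\cR\partial_sF_++o(\delta)$. The flux through the cap for $w\le a\delta$ is
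\[
\frac\delta{32\pi}\int_{s\le a,\ |p|\le Y}|\cR\partial_sF_+|^2\,ds\,dp+o(\delta).
\]
Add the southern cap and use \eqref{ann}. Letting $\delta\to0$ and then $Y\to\infty$, we get
\[
\delta^{-1}\big(M-m_+(a\delta)\big)\to\nu_+((-\infty,a]).
\]
Since $M/\delta\to1$, Theorem \ref{scat} is proved.

\subsection{Choice of the seed}
Fix a radial density $\mu$ of integral $1$, with smooth square root and compact support in $\rho\ge1$. Fix an even $f\in C_c^\infty(-1,1)$ with $\int f'^2=1$. For $0<\lambda<1$ put
\[
f_\lambda(s)=\lambda^{1/2}f(s/\lambda),\qquad\Phi=\sqrt{8\pi\mu}\,f_\lambda .
\]
The density associated with $\Phi$ is $\mu$, so $\xi_0$ does not depend on $\lambda$.

\begin{lemma}\label{thin}
As $\lambda\to0$, the measure $\nu_\pm$ converges weakly to the image of $\mu\,dy$ under the function $D_\pm=\varphi_\pm-y\cdot\nabla\varphi_\pm$.
\end{lemma}

\begin{proof}
For $G\in C_c^\infty(\R^3)$, an integration by parts in $y$ gives
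\[
s\,\cR\partial_sG=\cR\big(s\partial_sG+G+y\cdot\nabla_yG\big).
\]
Take $G=\phi(y)f_\lambda(s-\varphi_\pm(y))$ with $\phi\in C_c^\infty$. Both $f_\lambda$ and $sf_\lambda'$ are $O(\lambda)$ in $L^2$. Hence
\[
s\,\cR\partial_sG=\cR(D_\pm\partial_sG)+O_{L^2}(\lambda).
\]
Apply this with $\phi/(D_\pm-\omega)$ in place of $\phi$, for a nonreal number $\omega$, and divide by $s-\omega$. We obtain
\[
(s-\omega)^{-1}\cR\partial_sG=\cR\big((D_\pm-\omega)^{-1}\partial_sG\big)+O_{L^2}(\lambda).
\]
Since $\cR$ is an isometry, pairing with $\cR\partial_sG$ and summing over the components of $F_\pm$ gives
\[
\int\frac{d\nu_\pm(s)}{s-\omega}\longrightarrow\int\frac{\mu\,dy}{D_\pm-\omega}.
\]
Convergence of these Stieltjes transforms implies weak convergence.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathsf b$ be smooth, positive on $(0,1)$ and zero elsewhere, with $\int\mathsf b^2=1$. For $J\ge1$ put
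\[
x=J^{-1}\log\rho,\qquad\mu=\frac{\mathsf b(x)^2}{2\pi J\rho^2},\qquad\mathsf m(x)=\int_0^x\mathsf b^2 .
\]
The image of $\mu\,dy$ under $x$ is $\mathsf b^2dx$, and $\rho\,\partial_\rho\xi_0=2\mathsf m(x)$. Choose $\varphi=\xi_0$ near the support of $\mu$. There $\varphi_+=0$ and $\varphi_-=-2\xi_0$, so
\[
D_+=0,\qquad D_-=\text{const}-4J\int_0^x\mathsf m+4\mathsf m(x).
\]
The function $\int_0^x\mathsf m$ is strictly increasing on $(0,1)$, so the image of $\mathsf b^2dx$ under it has no atoms. For large $J$, the image of $\mu\,dy$ under $D_-$ therefore gives mass less than $\epsilon/4$ to every interval of length $3/\epsilon$.

By Lemma \ref{thin} we can next fix $\lambda$ so that $\nu_+([-\epsilon/4,\epsilon/4])>1-\epsilon/2$, and so that $\nu_-$ gives mass less than $\epsilon/2$ to every interval of length $2/\epsilon$. Then fix $a\ge2$ with $\nu_\pm((a,\infty))<\epsilon/2$.

We apply Theorem \ref{scat}. The functions $s\mapsto\delta^{-1}m_\pm(s\delta)$ are monotone and tend to $M/\delta$ at $-\infty$. Their limits $\nu_\pm((s,\infty))$ are continuous. So the convergence is uniform on $(-\infty,a]$. Since $M/\delta\to1$, properties (3), (4) and (5) hold for small $\delta$, with $w_1=a\delta$.
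\end{proof}

\end{document}
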